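# Global existence for compressible nonlinear elastic waves in two space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small, smooth, localized disturbances of a two-dimensional compressible isotropic hyperelastic material exist globally under three null conditions on the stored energy. The data need no symmetry and no compact support. This is the planar counterpart of the theorem of Sideris and Agemi. Each condition is necessary for stability, and the shear condition corrects the one proposed in the literature. The quadratic condition alone gives almost global existence.

## 1. Introduction

### 1.1. The problem

The displacement $u(t,x)\in\mathbb R^2$, $x\in\mathbb R^2$, of a homogeneous hyperelastic material satisfies
$$\partial_t^2u=\operatorname{div}DW(I+\nabla u),\tag{1.1}$$
where $(\nabla u)_{ij}=\partial_ju^i$ and $(\operatorname{div}H)_i=\sum_j\partial_jH_{ij}$. We assume that $W$ is smooth near $I$ and that $W(OFO^T)=W(F)$ for $O\in O(2)$. This holds for every frame-indifferent isotropic material. Then
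$$V(p,s):=W\begin{pmatrix}1+p&0\\ s&1\end{pmatrix}=V_0+V_1p+\frac{c_1^2}2p^2+\frac{c_2^2}2s^2+P(p,s)+O(|p|^5+|s|^5),$$
$$P(p,s)=\alpha p^3+\beta ps^2+\gamma_1p^4+\gamma_2s^4+\gamma_3p^2s^2 .$$
As usual, the pressure and shear speeds are assumed to satisfy $c_1>c_2>0$. Put
$$\kappa_1=4\gamma_1,\qquad \kappa_2=4\gamma_2-\frac{2\beta^2}{c_1^2-c_2^2}.$$
Our **null conditions** are
$$\alpha=\kappa_1=\kappa_2=0.\tag{1.2}$$

They have a simple meaning. The squared speeds of plane waves are the eigenvalues of $D^2V$. Along the integral curves of the corresponding eigenvectors through the origin, these are
$$c_1^2+6\alpha p+3\kappa_1p^2+O(p^3)\qquad\text{and}\qquad c_2^2+3\kappa_2s^2+O(s^3).$$
So (1.2) says that both families are linearly degenerate to second order. The quadratic pressure–shear coupling $\beta$ need not vanish.

### 1.2. Previous results

In three dimensions, John [J] and Klainerman–Sideris [KS] proved almost global existence. Sideris [S] and Agemi [Ag] proved global existence under the quadratic null condition.

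In two dimensions, the known results are as follows.

- For scalar equations, Alinhac [Al] proved global existence under quadratic and cubic null conditions. Cai–Lei–Masmoudi [CLM] removed the compact support assumption for a class of equations; see also Hou–Yin [HY].
- For incompressible materials, which have one wave speed, see Lei–Sideris–Zhou [LSZ] for almost global existence, and Lei [L] and Wang [W] for global existence.
- For systems with several speeds, Hoshiga [Ho] obtained global existence under strong null conditions on the quadratic terms.
- For (1.1), Zha [Z1] proposed the conditions $\alpha=\gamma_1=\gamma_2=0$, written there as $d_1=e_1=e_2=0$. He proved global existence for compactly supported *radial* data, which produce no shear waves. He also noted almost global existence for such data when $\alpha=0$.
- Lai–Yin–Zhou [LYZ] treat a special class of elastic wave systems. Further partial results are listed in [Z2].

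The problem without symmetry is posed in [Z1, Remark 5.3], where the quadratic pressure–shear interaction is identified as the obstacle. It is recorded as open in [Z2] and in [LYZ] (October 2025).

### 1.3. The new result

Rescale and translate time so that $c_2=1$, $c_1=c>1$, and the data are $(u,u_t)|_{t=2}=(u_0,u_1)$. Let $\Omega=x_1\partial_2-x_2\partial_1$ and $S=t\partial_t+x\cdot\nabla$. Put $u^\perp=(-u^2,u^1)$ and $\tilde\Omega u=\Omega u-u^\perp$.

For a word $a$ of length $|a|$ in the fields
$$Z\in\{\partial_t,\ \partial_1,\ \partial_2,\ \tilde\Omega,\ S-1\},$$
write $u^a=Z^au$. Let $\|\cdot\|$ be the $L^2(\mathbb R^2)$ norm and $\partial=(\partial_t,\nabla)$. With $\varepsilon$ the size of the data as below, define
$$\mathcal E_k(t)=\varepsilon+\sup_{2\le s\le t}\ \max_{|a|\le k}\|\partial u^a(s)\|.$$

**Theorem.** *There are an integer $n$ depending only on $c$, and constants $\varepsilon_0,\delta,C>0$ depending on $W$, with the following properties. Put $N=2n$ and $M=n+6$. Let $u_0,u_1$ be Schwartz functions with*
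$$\sum_{j\le N+1}\|\langle x\rangle^{N+1}\nabla^j(u_0,u_1)\|\le\varepsilon\le\varepsilon_0 .\tag{1.3}$$

**(a)** *If (1.2) holds, then (1.1) has a unique global smooth solution, and for all $t\ge2$*
$$\mathcal E_M(t)\le C\varepsilon,\qquad \|\nabla u(t)\|_{L^\infty}\le C\varepsilon t^{-1/2}.$$

**(b)** *If only $\alpha=0$, the solution exists and obeys these bounds for $2\le t\le\exp(1/(C\varepsilon^2))$.*

**(c)** *If (1.2) fails, the rest state is unstable. There is a pair $(\bar u_0,\bar u_1)\in C_c^\infty$ such that, for every sufficiently small $\varepsilon>0$, the solution with data $\varepsilon(\bar u_0,\bar u_1)$ has $\mathcal E_M(t)>\delta$ at some time in its lifespan.*

When $\beta=0$, Zha's conditions coincide with (1.2), and (a) answers his question affirmatively. When $\beta\ne0$, his conditions give $\kappa_2\neq0$, so by (c) they do not yield global solutions that stay small in $\mathcal E_M$. Part (c) proves instability only; I do not prove that a shock forms.

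**Examples.** The Hadamard materials $W=\frac12c_2^2|F|^2+f(\det F)$ with $f''(1)>0$ satisfy (1.2) exactly when $f'''(1)=f''''(1)=0$.

John's semilinear materials
$$W=c_2^2\operatorname{dist}^2(F,SO(2))+\tfrac12(c_1^2-2c_2^2)\big(\operatorname{tr}\sqrt{F^TF}-2\big)^2$$
always satisfy (1.2). Here $V$ is a quadratic polynomial minus $2(c_1^2-c_2^2)\sqrt{(2+p)^2+s^2}$. Hence $\alpha=\gamma_1=0$, $\beta=(c_1^2-c_2^2)/4$ and $\gamma_2=(c_1^2-c_2^2)/32$. In particular, (a) applies to $W=\operatorname{dist}^2(F,SO(2))$.

### 1.4. Method

We start from the idea of [CLM]: integrate a divergence-form equation once, so that the unknown becomes the derivative of a potential. The energy of the potential then replaces Hardy's inequality and compact support.

We apply this to the two Helmholtz potentials, which gains a factor $t^{-1/4}$. With this gain, the scaling identities of [KS] can be integrated to algebraic relations. These show that, near the shear cone, $\operatorname{div}u$ is a fixed multiple of $(\operatorname{curl}u)^2$ up to an integrable error. This determines $\kappa_2$ and bounds the low-order energy.

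At top order we use Alinhac's ghost weight [Al] at the pressure cone. That weight has no sign at the shear cone, which pressure waves cross. There we use a multiplier close to $S/t$. (Scaling multipliers go back to Morawetz; see also [LYZ].)

The resulting top-order bound grows like a possibly large power of $t$, but *the power does not depend on the number of derivatives*. Interpolation, in the spirit of Nash–Moser arguments, makes this loss harmless.

## 2. Preliminaries

Let $(r,\theta)$ be polar coordinates, $\omega=x/r$ and $\tau=\omega^\perp$. For matrices, write $H:H'=\sum H_{ij}H'_{ij}$ and
$$E_1=\omega\otimes\omega,\qquad E_2=\tau\otimes\omega,\qquad \Pi_iH=H-(H:E_i)E_i .$$
Put $q_i=r-c_it$ and $\nu=\frac14\min(1,c-1)$. The zones $\mathcal Z_i=\{|q_i|\le\nu t\}$, $i=1,2$, are disjoint. Let $\mathcal Z_0$ be the complement of their union.

**Reduction.** The invariant linear forms on matrices are the multiples of $\operatorname{tr}H$. The invariant quadratic forms are spanned by $|H|^2$, $(\operatorname{tr}H)^2$ and $\det H$. Constants, the trace and the determinant do not contribute to (1.1). We may therefore assume
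$$W(I+H)=\tfrac12AH:H+R(H),\qquad AH=H+(c^2-1)(\operatorname{tr}H)I,\qquad R(H)=O(|H|^3).$$
By invariance, $R(pE_1+sE_2)=P(p,s)+O(|p|^5+|s|^5)$ for every $\omega$. In particular,
$$\alpha=0\quad\Longrightarrow\quad D^3R(0)[E_i,E_i,E_i]=0,\qquad i=1,2.\tag{2.1}$$

Standard local theory [HKM] gives a unique smooth solution, which continues as long as $\|\partial u\|_{H^3}$ stays small. Weighted energy estimates propagate the Schwartz class, which justifies all integrations by parts below. By (1.3) and the equation,
$$\|\langle x\rangle u^a(2)\|+\|\langle x\rangle\partial u^a(2)\|\lesssim\varepsilon\qquad(|a|\le N).$$

**Commutation.** Put $G=\nabla u$, $G^a=\nabla u^a$, $Q=DR(G)$ and $\mathcal Lv=v_{tt}-\operatorname{div}(A\nabla v)$. Each $Z$ generates a group of symmetries of (1.1). Differentiate the equation for $e^{\lambda_1Z_1}\cdots e^{\lambda_kZ_k}u$ once in each parameter. This gives
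$$\mathcal Lu^a=\operatorname{div}Q^a,\qquad Q^a:H=\sum D^{j+1}R(G)[G^{b_1},\dots,G^{b_j},H].\tag{2.2}$$
The sum runs over the partitions of $a$ into nonempty subwords $b_1,\dots,b_j$. For the empty word, $Q^a=Q$.

The matrices $G^a$ and $Q^a$ arise from $G$ and $Q$ by applying $\partial$, $S$, and $\Omega$ plus a constant linear map. Let $d=\operatorname{div}u$ and $\rho=\operatorname{curl}u=\partial_1u^2-\partial_2u^1$. Then
$$\operatorname{div}u^a=\Gamma^ad,\qquad \operatorname{curl}u^a=\Gamma^a\rho,$$
where $\Gamma^a$ is the corresponding word in $\partial,\Omega,S$.

Write $|G|_k=\max_{|a|\le k}|G^a|$, and define $|u|_k$ and $|Q|_k$ likewise.

**Sobolev inequalities.** Integration in $r$ and the Sobolev inequality on the circle give
$$r|f(x)|^2\lesssim\sum_{j\le1}\|\Omega^jf\|\,\|\partial_r\Omega^jf\|,\qquad \int_0^\infty|f(r\omega)|^2r\,dr\lesssim\sum_{j\le1}\|\Omega^jf\|^2.\tag{2.3}$$
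Morrey's inequality and the embedding $H^1\subset L^{16/7}$ give, for $\varrho\ge\frac12$,
$$\|f\|_{L^\infty(r\le\varrho)}\lesssim\varrho^{-1}\|f\|_{L^2(r\le\varrho)}+\varrho^{1/8}\|\nabla f\|_{H^1(r\le\varrho)}.\tag{2.4}$$

**Standing hypothesis.** We take $n\ge50$ and work on an interval $[2,T]$ on which
$$\mathcal E_M\le\delta.\tag{H}$$
Here $\delta$ is small depending on $W$ and $n$. Implicit constants may depend on $W$ and $n$, but not on $\delta$, $\varepsilon$ or $T$.

By (H), $|G|_{M-2}\lesssim\delta$. In a product of total order at most $N$, at most one factor has order greater than $n$. Hence
$$|Q^a|\lesssim|G|_{\lfloor|a|/2\rfloor}|G|_{|a|}\qquad(|a|\le N).\tag{2.5}$$

**Lemma 1 (interpolation).** *For $t\ge4$ and $j<k<l\le N$,*
$$\mathcal E_k(t)\lesssim\mathcal E_j(t)^{\frac{l-k}{l-j}}\,\mathcal E_l(t)^{\frac{k-j}{l-j}}.$$

*Proof.* Let $f=u^a$ with $|a|\le k-1$. Taylor's formula reads
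$$\lambda Zf=e^{\lambda Z}f-f-\int_0^\lambda(\lambda-\lambda')e^{\lambda'Z}Z^2f\,d\lambda'.$$
Use it at a time $s\in[2,t]$ with $|\lambda|\le\frac14$, taking $\lambda>0$ if $s\le3$ and $\lambda<0$ otherwise. Then only times in $[2,t]$ occur, so
$$\mathcal E_k\lesssim|\lambda|^{-1}\mathcal E_{k-1}+|\lambda|\mathcal E_{k+1}.$$
The choice $|\lambda|=\frac14(\mathcal E_{k-1}/\mathcal E_{k+1})^{1/2}$ gives $\mathcal E_k^2\lesssim\mathcal E_{k-1}\mathcal E_{k+1}$. Thus $\log\mathcal E_k+Ck^2$ is convex in $k$ for a suitable $C$. ∎

## 3. Potentials and pointwise decay

No null condition is used in this section, except in Proposition 4(iv).

**Lemma 2.** *Let $\mathcal Lv=\operatorname{div}H$, and let $\zeta=\zeta_0(x/t)$ with $\zeta_0\in C_c^\infty(|y|<\frac34)$. Then*
$$\|\zeta\nabla v\|\lesssim Y:=t^{-1}\sum_{j\le2}\|S^jv\|_{L^2(\operatorname{supp}\zeta)}+\|\zeta H\|.$$

*Proof.* With $D=r\partial_r$ we have
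$$t^2\partial_t^2=D^2+D-2DS+S^2-S.\tag{3.1}$$
Insert this in the equation and pair with $\zeta^2v$. Integrate by parts once in the terms containing $D^2$, $DS$ or $\operatorname{div}$. This gives
$$\int\zeta^2\big(A\nabla v:\nabla v-t^{-2}|Dv|^2\big)\,dx\lesssim Y\big(\|\zeta\nabla v\|+Y\big).$$
The left side is at least $\frac7{16}\|\zeta\nabla v\|^2$. ∎

**Lemma 3 (potential estimate).** *For $k\le n+1$,*
$$|G|_k\lesssim t^{-1/2}\mathcal E_{k+3}\ \text{ everywhere},\qquad |G|_k\lesssim t^{-7/8}\mathcal E_{k+3}\ \text{ for }r\le t/2.\tag{3.2}$$
*For $|a|\le N$,*
$$|Q^a|\lesssim\delta t^{-1/2}|G|_{|a|},\qquad \|u^a\|\lesssim t^{1/2}\mathcal E_{|a|}.\tag{3.3}$$

*Proof.* Apply Lemma 2 to $v=\partial_ju^b$ for $|b|\le k\le n+2$, with $\zeta=1$ on $r\le t/2$. By (2.2),
$$|\nabla Q^b|\lesssim\delta\max_{|b'|\le k}|\nabla G^{b'}|,$$
so the source can be absorbed. We obtain $\|\zeta\nabla G^b\|\lesssim t^{-1}\mathcal E_{k+2}$. Now (3.2) follows from (2.4) for $r\le t/2$, and from (2.3) for $r\ge t/2$. With (2.5) this gives the bound on $Q^a$.

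Next write $u^a=u^a_{\rm free}+\nabla\phi+\nabla^\perp\psi$. Here $u^a_{\rm free}$ solves $\mathcal Lv=0$ with the data of $u^a$. The potentials have zero data and solve
$$(\partial_t^2-c^2\Delta)\phi=\Delta^{-1}\operatorname{div}\operatorname{div}Q^a,\qquad(\partial_t^2-\Delta)\psi=\Delta^{-1}\operatorname{curl}\operatorname{div}Q^a .$$
The operators on the right are bounded on $L^2$. The energy inequality therefore gives
$$\|\nabla\phi\|+\|\nabla\psi\|\lesssim\int_2^t\|Q^a(s)\|\,ds\lesssim t^{1/2}\mathcal E_{|a|}.$$
Finally, $\|u^a_{\rm free}\|\lesssim\varepsilon t^{1/2}$. This follows from $|\sin(c_i(t-2)|\xi|)|/|\xi|\lesssim(t/|\xi|)^{1/2}$ and $\|f\|_{\dot H^{-1/2}}\lesssim\|f\|_{L^{4/3}}\lesssim\|\langle x\rangle f\|$. ∎

Since $G^a\tau=r^{-1}\Omega u^a$, (2.3) and (3.3) yield the basic gain:
$$|u^a|\lesssim t^{-1/4}\mathcal E_{|a|+1},\qquad|G^a\tau|\lesssim t^{-5/4}\mathcal E_{|a|+2}\qquad(r\ge t/4,\ |a|\le N-2).\tag{3.4}$$

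**Proposition 4.** *The following hold whenever the energy on the right has order at most $N$.*

(i) *In $\mathcal Z_0$, $|G^a|\lesssim t^{-5/4}\mathcal E_{|a|+5}$.*

(ii) *For $r\ge t/4$ and $i=1,2$,*
$$\Big(\frac{r^2}{t^2}-c_i^2\Big)\,G^a:E_i=Q^a:E_i+O\big(rt^{-9/4}\mathcal E_{|a|+3}\big).\tag{3.5}$$

(iii) *In $\mathcal Z_i$, $i=1,2$, we have $|\Pi_iG^a|\lesssim t^{-1}\mathcal E_{|a|+3}$.*

(iv) *If $\alpha=0$, then $|G^a|\lesssim t^{-1/2}\langle q_i\rangle^{-1/2}\mathcal E_{|a|+5}$ in $\mathcal Z_i$, $i=1,2$.*

*Proof of (ii).* Write $u^a=f_1\omega+f_2\tau$, so that $G^a:E_i=\partial_rf_i$. The field $\tilde\Omega$ acts on $f_1,f_2$ as $\partial_\theta$. By (3.1),
$$t^2\partial_t^2f_i=\partial_r(r^2\partial_rf_i-2rSf_i)+(S^2+S)f_i .$$
We also have
$$\operatorname{div}(AG^a)=c^2\nabla\Gamma^ad+\nabla^\perp\Gamma^a\rho,\qquad \operatorname{div}Q^a=(\partial_rQ^a)\omega+r^{-1}(\Omega Q^a)\tau,$$
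$$\Gamma^ad=\partial_rf_1+\frac{f_1+\partial_\theta f_2}r,\qquad\Gamma^a\rho=\partial_rf_2+\frac{f_2-\partial_\theta f_1}r.$$
Use $r^{-1}\partial_r\partial_\theta f=\partial_r(r^{-1}\partial_\theta f)+r^{-2}\partial_\theta f$. The two polar components of (2.2) then take the form
$$\partial_r\Psi_i=\Theta_i,\qquad\Psi_i=\Big(\frac{r^2}{t^2}-c_i^2\Big)\partial_rf_i-Q^a:E_i+\Lambda_i .\tag{3.6}$$
Here $\Lambda_i$ is $-2rt^{-2}Sf_i$ plus a constant linear combination of the $r^{-1}f_j$ and $r^{-1}\partial_\theta f_j$. For $r\ge t/4$,
$$|\Theta_i|\lesssim t^{-2}|u|_{|a|+2}+r^{-1}|Q|_{|a|+1}.$$

Fix a ray and an interval $J=[\varrho,2\varrho]$ on it, with $\varrho\ge t/4$. By (2.3), (2.5) and (3.3),
$$\sup_J|u|_{|a|+2}\lesssim t^{-1/4}\mathcal E_{|a|+3},\qquad\int_J|Q|_{|a|+1}\,dr\lesssim\varrho^{-1}\mathcal E_{|a|+2}.$$
Hence $\sup_J|\Lambda_i|$ and $\int_J|\Theta_i|\,dr$ are $O(\varrho t^{-9/4}\mathcal E_{|a|+3})$. So is the mean of $\Psi_i$ over $J$, as one sees by integrating its first term by parts. By (3.6), $\sup_J|\Psi_i|$ obeys the same bound. This proves (3.5).

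*Proof of (iii).* In $\mathcal Z_i$, use (3.5) with the other index. Its coefficient is bounded away from zero there, and $|Q^a|\lesssim t^{-1}\mathcal E_{|a|+2}$ by (3.3) and (2.3). The remaining components of $\Pi_iG^a$ are covered by (3.4).

*Proof of (i).* In $\mathcal Z_0\cap\{r\ge t/4\}$, both coefficients in (3.5) have size $\gtrsim r/t$. Thus $|G|_k\lesssim\delta|G|_k+t^{-5/4}\mathcal E_{k+3}$, and we absorb the first term.

For the interior, Lemma 2 applied to $u^a$, together with (3.3), gives
$$\|G^a\|_{L^2(r\le t/2)}\lesssim t^{-1/2}\mathcal E_{|a|+2}.$$
Apply Lemma 2 again, now to $\partial_ju^a$, with $\zeta$ supported in $r\le t/2$ and equal to $1$ on $r\le t/4$. By (2.5) and (3.2),
$$\|\nabla G^a\|_{L^2(r\le t/4)}\lesssim t^{-7/8}\big\||G|_{|a|+2}\big\|_{L^2(r\le t/2)}\lesssim t^{-11/8}\mathcal E_{|a|+4}.$$
Now (2.4) gives (i) for $r\le t/4$.

*Proof of (iv).* By (2.1), every quadratic term of $Q^b:E_i$ contains a factor $\Pi_iG^{b'}$. Thus (iii) and (3.2) give, in $\mathcal Z_i$,
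$$|Q^b:E_i|\lesssim t^{-1}\big(|G|_{|b|}+\mathcal E_{|b|+3}|G|_n\big).$$
It follows that $\|\partial_rQ^a:E_i\|_{L^2(\mathcal Z_i)}\lesssim t^{-1}\mathcal E_{|a|+4}$. Expanding the derivative in (3.6) and using (3.3), we obtain
$$\|q_i\partial_r^2f_i\|_{L^2(\mathcal Z_i)}\lesssim\mathcal E_{|a|+4}.$$
Put $y=\partial_rf_i$ and integrate $\partial_r(q_iy^2)$ from $r=c_it$. In $\mathcal Z_i$ this gives
$$|q_i|\int_0^{2\pi}y^2\,d\theta\lesssim t^{-1}\int_{\mathcal Z_i}\big(y^2+|y|\,|q_i\partial_ry|\big)dx\lesssim t^{-1}\mathcal E_{|a|+4}^2 .$$
The same holds for $\partial_\theta y$, with $\mathcal E_{|a|+5}$. The Sobolev inequality on the circle, (2.3) and (iii) finish the proof. ∎

In particular, for $|a|\le N-5$ we have, everywhere,
$$|G^a|\lesssim t^{-1/2}\mathcal E_{|a|+5},\qquad G^a=(\Gamma^ad)E_1+(\Gamma^a\rho)E_2+O(t^{-5/4}\mathcal E_{|a|+5}).\tag{3.7}$$

We can now identify the effective nonlinearity. Put
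$$\beta_*=-\frac{\beta}{c^2-1},\qquad \tilde d=d-\beta_*\rho^2 .$$

**Proposition 5.** *Let $|a|\le N-5$ and $\mathcal E=\mathcal E_{|a|+5}$. Then*
$$|\Gamma^a\rho|\lesssim t^{-5/4}\mathcal E\ \text{ outside }\mathcal Z_2,\qquad|\Gamma^a\tilde d|\lesssim t^{-5/4}\mathcal E\ \text{ outside }\mathcal Z_1.\tag{3.8}$$
*Write $f\approx f'$ if $|f-f'|\lesssim t^{-5/4}\mathcal E\min(|G|_{|a|},t^{-1/2})$. Then, everywhere,*
$$Q^a:E_1\approx\Gamma^a(3\alpha d^2+\kappa_1d^3+\beta\rho^2),\qquad Q^a:E_2\approx\kappa_2\Gamma^a(\rho^3).\tag{3.9}$$

*Proof.* Consider a product of components of the $G^b$, of total order at most $|a|$. At most one factor has order greater than $n$. By (3.7), the product is therefore $\approx0$ in either of two cases:

- it has at least four factors;
- it has at least two factors, and one of them, of order $|b|$, is $O(t^{-5/4}\mathcal E_{|b|+5})$.

Write $R(H)=P(\operatorname{tr}H,H_{21}-H_{12})+R'(H)+O(|H|^5)$. The polynomial $R'$ has terms of degrees three and four, and it vanishes on $\operatorname{span}(E_1,E_2)$ for every $\omega$. So each term that it contributes to $Q^a:E_i$ contains a factor $G^b\tau$. Consequently
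$$Q^a:E_1\approx\Gamma^a(3\alpha d^2+\beta\rho^2+4\gamma_1d^3+2\gamma_3d\rho^2),\qquad Q^a:E_2\approx\Gamma^a(2\beta d\rho+4\gamma_2\rho^3+2\gamma_3d^2\rho).\tag{3.10}$$

In $\mathcal Z_0$, (3.8) follows from Proposition 4(i).

In $\mathcal Z_1$, Proposition 4(iii) bounds $\Gamma^b\rho$ by $t^{-1}\mathcal E_{|b|+3}$. Then (3.10) gives $|Q^a:E_2|\lesssim t^{-3/2}\mathcal E$, and (3.5) with $i=2$ gives (3.8).

In $\mathcal Z_2$, Proposition 4(iii) bounds $\Gamma^bd$ in the same way. So (3.5) with $i=1$ reads
$$(r^2/t^2-c^2)\,\Gamma^ad=\beta\,\Gamma^a(\rho^2)+O(t^{-5/4}\mathcal E).$$
By (3.5) with $i=2$, $|(r^2/t^2-1)\Gamma^b\rho|\lesssim t^{-1}\mathcal E_{|b|+5}$. Hence $|(r^2/t^2-1)\Gamma^a(\rho^2)|\lesssim t^{-3/2}\mathcal E$. Since $\beta/(r^2/t^2-c^2)=\beta_*+O(|r^2/t^2-1|)$, (3.8) follows.

The zones are disjoint. Thus, by (3.8), a product containing both a derivative of $\tilde d$ and a derivative of $\rho$ is $\approx0$ everywhere. Substitute $d=\tilde d+\beta_*\rho^2$ in the mixed terms of (3.10). Since $2\beta\beta_*+4\gamma_2=\kappa_2$, we obtain (3.9). ∎

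## 4. A polynomial bound at top order

**Proposition 6.** *There is a number $p_0$, depending only on $c$ and not on $n$, such that $\alpha=0$ and (H) imply $\mathcal E_N(t)\lesssim\varepsilon t^{p_0}$.*

*Proof.* In Steps 1–3, all constants depend only on $c$.

**Step 1. The multiplier.** Choose $\chi\in C_c^\infty((1-\nu,1+\nu))$ with $0\le\chi\le1$ and $\chi=1$ near $1$. Put
$$h=\chi(r/t)\Big(1-\frac{\langle q_2\rangle}t\Big),\qquad\mu=1-h,\qquad X=\partial_t+h\partial_r .$$
Then $t^{-1}\le\mu\le1$. We have $\mu\sim\langle q_2\rangle/t$ in $\mathcal Z_2$, and $h=0$ elsewhere. Direct calculation gives
$$|h_r|+\frac hr\lesssim\frac1t,\qquad|h_t+h_r|+\Big|\frac hr-\frac1t\Big|\lesssim\frac\mu t.\tag{4.1}$$
In $\mathcal Z_2$,
$$X=t^{-1}S+(h-r/t)\partial_r,\qquad t^{-1}+|h-r/t|\lesssim\langle q_2\rangle/t.\tag{4.2}$$

The ghost weight is
$$w=\big(\langle q_1\rangle-q_1+t^{-1}\big)^{-1}.$$
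It satisfies
$$t^{-1}\lesssim w\le t,\qquad 0\le w_r\le w/\langle q_1\rangle,\qquad w_t=-cw_r+w^2/t^2.$$
Moreover $w_r\sim w/\langle q_1\rangle$ in $\mathcal Z_1$, and $w_r\lesssim w/t$ elsewhere. For any rapidly decreasing $f$,
$$\frac d{dt}\int wf\,dx=\int(wXf+\dot wf)\,dx,\qquad\dot w:=Xw+w\operatorname{div}(h\omega)=-(c-h)w_r+O(w/t).\tag{4.3}$$

**Step 2. The energy identity.** Let $v=v^a=t^{1/2}u^a$, where $|a|\le N$. Then
$$\mathcal Lv-t^{-1}v_t+\tfrac34t^{-2}v=\operatorname{div}(t^{1/2}Q^a).\tag{4.4}$$
Put $\sigma=A\nabla v$, $v_\tau=(\nabla v)\tau$, and
$$\ell=\tfrac12(|v_t|^2-\sigma:\nabla v),\qquad e=\tfrac12(|v_t|^2+\sigma:\nabla v)+h\,v_t\cdot v_r,\qquad\mathcal F=\sigma^TXv+h\ell\omega .$$
The product rule gives
$$(\mathcal Lv-t^{-1}v_t)\cdot Xv=\partial_te-\operatorname{div}\mathcal F+K,$$
$$K=-h_t\,v_t\cdot v_r+h_r(\sigma\omega\cdot v_r+\ell)+\frac hr(\sigma\tau\cdot v_\tau+\ell)-\frac1t\,v_t\cdot Xv .$$

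Let $g^2=|v_t+v_r|^2+|v_\tau|^2+(\operatorname{div}v)^2$. Since
$$2e=h|v_t+v_r|^2+\mu(|v_t|^2+|v_r|^2)+|v_\tau|^2+(c^2-1)(\operatorname{div}v)^2,$$
we have
$$e\sim g^2+\mu|\partial v|^2,\qquad|Xv|^2\lesssim e.\tag{4.5}$$
Also $\omega\cdot v_r=\operatorname{div}v-\tau\cdot v_\tau$. Hence $|\omega\cdot v_r|+|\omega\cdot v_t|+|\Pi_2\nabla v|\lesssim g$. Modulo $O(g^2)$, it follows that
$$\ell\equiv v_t\cdot(v_t+v_r),\qquad\sigma\omega\cdot v_r+\ell\equiv-v_t\cdot v_r,\qquad\sigma\tau\cdot v_\tau\equiv0,\qquad\sigma\omega\cdot v_t\equiv v_t\cdot v_r .$$
Therefore $\mathcal F\cdot\omega=\mu\,v_t\cdot v_r+O(g^2)$, and
$$K=\Big(\frac\mu t-h_t-h_r\Big)v_t\cdot v_r+\Big(\frac hr-\frac1t\Big)v_t\cdot(v_t+v_r)+O(g^2/t).$$
By (4.1) and (4.5),
$$|K|\lesssim e/t,\qquad|\mathcal F\cdot\omega|\lesssim e.\tag{4.6}$$

**Step 3. The ghost term.** We have
$$\int w(\partial_te-\operatorname{div}\mathcal F)=\frac d{dt}\int we+\int w_r(ce+\mathcal F\cdot\omega)-\int\frac{w^2}{t^2}e .$$
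The last integrand is at most $we/t$. Outside $\mathcal Z_1$, the middle integrand is $O(we/t)$ by (4.6).

In $\mathcal Z_1$ we have $h=0$. Write $v_t=y_1\omega+y_2\tau$, $v_\tau=z_1\omega+z_2\tau$ and $\eta=\tau\cdot v_r$. Completing a square gives
$$2(ce+\mathcal F\cdot\omega)=c\Big(y_1+c\operatorname{div}v-\frac{z_2}c\Big)^2+\Big(2c-\frac1c\Big)z_2^2+cz_1^2+c(y_2^2+\eta^2)+2y_2\eta .$$
Since $c>1$, this is $\gtrsim|\Pi_1\nabla v|^2+(\tau\cdot v_t)^2$.

Define
$$\mathcal H=\sum_{|a|\le N}\int w\big(e[v^a]+t^{-2}|v^a|^2\big),\qquad\mathcal D=\sum_{|a|\le N}\int_{\mathcal Z_1}\frac w{\langle q_1\rangle}\big(|\Pi_1\nabla v^a|^2+(\tau\cdot v^a_t)^2\big).$$
The inequality $t^{-2}|v||Xv|\lesssim t^{-1}(e+t^{-2}|v|^2)$ handles the zeroth-order term of (4.4). Together with (4.3) and $\dot w\le Cw/t$, it also bounds $\frac d{dt}\int wt^{-2}|v|^2$ from above. Summing over $a$, we obtain
$$\mathcal H'+C_0^{-1}\mathcal D\le\frac{C_0}t\mathcal H+\sum_{|a|\le N}\int w\,Xv^a\cdot\operatorname{div}(t^{1/2}Q^a).\tag{4.7}$$
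The same inequality was used for each word separately, so **$C_0$ depends only on $c$**.

**Step 4. The coefficients of the nonlinear terms.** From now on, constants may depend on $W$ and $n$.

In each term of (2.2), single out a longest subword $b$. Then $t^{1/2}Q^a:H$ is a sum of terms $B(\nabla v^b,H)$, where $B=B(t,x)$ is a symmetric bilinear form and either $b=a$ or $|b|<|a|$. For the empty word, take $B=\int_0^1D^2R(sG)\,ds$.

Each $B'\in\{B,\partial B,SB\}$ has the form
$$B'=D^3R(0)[\tilde G,\cdot,\cdot]+O(|G|_{n+1}^2),$$
where $\tilde G$ is a constant linear combination of the $G^{b'}$ with $|b'|\le n+1$. Proposition 4 gives $|B'|\lesssim\delta/t$ in $\mathcal Z_0$. In $\mathcal Z_i$, Proposition 4 and (2.1) give
$$|B'(H,H')|\lesssim\frac\delta{t^{1/2}\langle q_i\rangle^{1/2}}\big(|\Pi_iH||H'|+|H||\Pi_iH'|\big)+\frac\delta t|H||H'|.$$
Thus, in $\mathcal Z_i$,
$$|B'(H,H')|\lesssim\frac\delta{\langle q_i\rangle}[H]_i[H']_i,\qquad[H]_i^2:=|\Pi_iH|^2+\frac{\langle q_i\rangle}t|H|^2.\tag{4.8}$$
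By (4.5), for $|b|\le N$,
$$\int_{\mathcal Z_2}w[\nabla v^b]_2^2\lesssim\mathcal H,\qquad\int_{\mathcal Z_1}\frac w{\langle q_1\rangle}\big([\nabla v^b]_1^2+[v^b_t\otimes\omega]_1^2\big)\lesssim\mathcal D+\frac{\mathcal H}t.\tag{4.9}$$

**Step 5. Integration by parts along $X$.** Call a term *acceptable* if it is $O(\delta(\mathcal D+\mathcal H/t))$. After a spatial integration by parts, each nonlinear term in (4.7) equals
$$I-\int B(\nabla v^b,Y),\qquad I=-\int wB(\nabla v^b,X\nabla v^a),$$
where
$$Y=w\Big(h_r\,v^a_r\otimes\omega+\frac hr\,v^a_\tau\otimes\tau\Big)+w_r\,Xv^a\otimes\omega .$$
In $\mathcal Z_2$ we have $[Y]_2\lesssim wt^{-1}e[v^a]^{1/2}$. Elsewhere $Y=w_rv^a_t\otimes\omega$, with $w_r\le w$. So the term containing $Y$ is acceptable, by Step 4.

By (4.3),
$$I=-\frac d{dt}\int wB(\nabla v^b,\nabla v^a)+\int(\dot wB+wXB)(\nabla v^b,\nabla v^a)+\int wB(X\nabla v^b,\nabla v^a).\tag{4.10}$$
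The middle term is acceptable, for the following reasons.

- In $\mathcal Z_2$ we have $|\dot w|\lesssim w/t$. For $XB$, the factor $\langle q_2\rangle/t$ from (4.2) turns the factor $\delta/\langle q_2\rangle$ in (4.8) into $\delta/t$.
- Elsewhere $X=\partial_t$ and $|\dot w|\lesssim w$. We use (4.8) and (4.9) in $\mathcal Z_1$, and $|B'|\lesssim\delta/t$ in $\mathcal Z_0$.

If $b=a$, the last term of (4.10) equals $-I$ by symmetry, and we move it to the left.

If $|b|<|a|$, then $S\nabla v^b$ and $\partial\nabla v^b$ are combinations, with bounded scalar coefficients, of the $\nabla v^{b'}$ with $|b'|\le N$. The last term is then acceptable by the argument just given for $XB$.

Finally, the integral under the time derivative in (4.10) is $O(\delta\mathcal H)$.

**Step 6. Conclusion.** We have found a function $\mathcal B(t)=O(\delta\mathcal H)$ such that
$$(\mathcal H+\mathcal B)'+C_0^{-1}\mathcal D\le C_0\mathcal H/t+C\delta(\mathcal D+\mathcal H/t).$$
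For $\delta$ small, this gives $(\mathcal H+\mathcal B)'\le2C_0t^{-1}(\mathcal H+\mathcal B)$. Hence $\mathcal H\lesssim\varepsilon^2t^{2C_0}$. Since $w\gtrsim t^{-1}$ and $\mu\ge t^{-1}$, we have $\|\partial u^a\|^2\lesssim t\mathcal H$. Take $p_0=C_0+1$. ∎

## 5. Proof of (a) and (b)

Fix an integer $n\ge144p_0+6$, and then fix $\delta$. Assume $\alpha=0$ and (H). Lemma 1, Proposition 6 and $\varepsilon\le\mathcal E_M$ give
$$\mathcal E_{M+6}(t)\lesssim t^{6p_0/(n-6)}\mathcal E_M(t)\le t^{1/24}\mathcal E_M(t).\tag{5.1}$$
For $t\le4$, this follows directly from Proposition 6.

Let $|a|\le M$. The ordinary energy identity is
$$\frac d{dt}\,\frac12\int\big(|u^a_t|^2+AG^a:G^a\big)=-\int Q^a:\partial_tG^a .\tag{5.2}$$
Apply (3.7) to $\partial_tG^a$ and (3.9) to $Q^a$. This gives
$$Q^a:\partial_tG^a=\beta\,\Gamma^a(\rho^2)\,\partial_t\Gamma^ad+\kappa_1\Gamma^a(d^3)\,\partial_t\Gamma^ad+\kappa_2\Gamma^a(\rho^3)\,\partial_t\Gamma^a\rho+O\big(t^{-5/4}\mathcal E_{M+6}|G|_{M+1}^2\big).$$
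By (5.1), the spatial integral of the error is $O(t^{-9/8}\mathcal E_M^3)$, which is integrable in time.

By (3.8), $\Gamma^a(\rho^2)\,\partial_t\Gamma^a\tilde d$ is an error of the same size. So the first term may be replaced by the exact derivative
$$\tfrac12\beta\beta_*\,\partial_t\big(\Gamma^a(\rho^2)\big)^2 .$$
By (3.2), its integral over $[2,t]\times\mathbb R^2$ is $O(\mathcal E_M(t)^4)$.

The remaining two terms vanish in case (a). In case (b), let $f$ be $d$ or $\rho$, and put $f^a=\Gamma^af$. For the empty word, $f^3f_t=\frac14\partial_tf^4$. Otherwise $\Gamma^a(f^3)=3f^2f^a+\Xi$, where all factors in $\Xi$ have order less than $|a|$. Then
$$\Gamma^a(f^3)\,\partial_tf^a=\partial_t\big(\tfrac32f^2(f^a)^2+\Xi f^a\big)-3ff_t(f^a)^2-f^a\partial_t\Xi .$$
Consider the quartic products inside the parentheses and in the last two terms. In each, all factors have order at most $M$, and at least two have order at most $n$. By (3.2), each has spatial integral $O(t^{-1}\mathcal E_M^4)$.

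Integrating (5.2) in time, we conclude that
$$\mathcal E_M(t)^2\le C_1\Big(\varepsilon^2+\mathcal E_M(t)^3+(|\kappa_1|+|\kappa_2|)\,\mathcal E_M(t)^4\log t\Big).\tag{5.3}$$

Enlarge $C_1$ so that $\mathcal E_M(2)^2\le C_1\varepsilon^2$, and put $L=2\sqrt{C_1}$. Take $\varepsilon$ so small that $L\varepsilon\le\delta$ and $L^3\varepsilon\le1$. Then (5.3) improves the bound $\mathcal E_M^2\le4C_1\varepsilon^2$ to $\mathcal E_M^2\le3C_1\varepsilon^2$, as long as
$$(|\kappa_1|+|\kappa_2|)L^4\varepsilon^2\log t\le1 .$$
Continuity and the local theory prove (a) and (b). The decay estimate is (3.2). ∎

## 6. Proof of (c)

If $\alpha\ne0$, put $i=1$, $m=1$ and $\kappa=3\alpha$. Otherwise put $m=2$ and choose $i$ with $\kappa:=\kappa_i\ne0$.

**The data.** Let $\phi\ne0$ be a radial solution of $\phi_{tt}=c_i^2\Delta\phi$ with $C_c^\infty$ data. Put $\bar u=\nabla\phi$ if $i=1$, and $\bar u=\nabla^\perp\phi$ if $i=2$. Then $\mathcal L\bar u=0$. Let $(\bar u_0,\bar u_1)$ be its data, normalized to have norm one in (1.3).

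We use Friedlander's radiation field [Hö, §6.2]. There is a smooth function $\phi_\infty\not\equiv0$, tending to zero with all its derivatives at $\pm\infty$, such that
$$(c_it)^{1/2}\,\partial_r^j\phi(t,c_it+q)\to\phi_\infty^{(j)}(q)\qquad\text{as }t\to\infty,$$
for every $j$ and $q$. Put $\Phi=\phi_\infty''$.

Suppose that the solution with data $\varepsilon(\bar u_0,\bar u_1)$ satisfies (H) throughout its lifespan. It is then global and smooth, and Section 3 applies. Conservation of energy gives $\mathcal E_0\lesssim\varepsilon$. Since $M\ge56$, Lemma 1 gives
$$\mathcal E:=\sup_t\mathcal E_7(t)\lesssim\varepsilon^{7/8}.$$
We derive a contradiction for small $\varepsilon$.

**A Burgers-type equation.** By uniqueness and rotation invariance, $u=f_1(t,r)\omega+f_2(t,r)\tau$. Put
$$U=r^{1/2}f_i,\qquad F=\tfrac12(U_r-U_t/c_i).$$
We work in the strip $|q_i|\le t^{1/4}$, $t\ge1/\varepsilon$, which lies in $\mathcal Z_i$.

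We have $U_t+c_iU_r=t^{-1}(SU-q_iU_r)$. Together with (3.4) and (3.7), this gives
$$F=(c_it)^{1/2}\partial_rf_i+O(t^{-3/4}\mathcal E).\tag{6.1}$$
Proposition 5 then gives
$$Q:E_i=\kappa(c_it)^{-(m+1)/2}F^{m+1}+O\big(t^{-7/4}\mathcal E+(2-m)t^{-3/2}\mathcal E^3\big).$$
Both error bounds persist under two $r$-derivatives, by the same estimates for words of length at most two.

The $i$-th polar component of the equation reads
$$-2c_i(F_t+c_iF_r)=U_{tt}-c_i^2U_{rr}=r^{1/2}\partial_r(Q:E_i)-\frac{3c_i^2}{4r^2}U+r^{-1/2}\tilde Q,$$
where $\tilde Q$ is a constant linear combination of the polar components of $Q$. Therefore
$$F_t+\big(c_i+\lambda t^{-m/2}F^m\big)F_r=\mathcal R,\qquad\lambda=\frac{(m+1)\kappa}{2c_i^{1+m/2}}\ne0,\tag{6.2}$$
$$|\mathcal R|+|\partial_r\mathcal R|\lesssim t^{-5/4}\mathcal E+(2-m)t^{-1}\mathcal E^3 .\tag{6.3}$$

**Starting values.** The function $\Phi^m$ is nonconstant and vanishes at $\pm\infty$. So there is a point $q_0$ at which
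$$b_0:=-m\lambda\,\Phi(q_0)^{m-1}\Phi'(q_0)>0.$$
Let $t_1=1/\varepsilon$. The energy inequality, (2.5) and (3.2) give
$$\|\nabla(u-\varepsilon\bar u)(t_1)\|_{H^2}\lesssim t_1^{1/2}\mathcal E^2\lesssim\varepsilon^{5/4}.$$
By (2.3) and (6.1), at the point $(t_1,c_it_1+q_0)$ we have
$$F=\varepsilon\Phi(q_0)+o(\varepsilon),\qquad F_r=\varepsilon\Phi'(q_0)+o(\varepsilon).$$

**The contradiction.** Follow the characteristic of (6.2) from this point, using the slow time
$$s=\varepsilon^m\int_{t_1}^t(t')^{-m/2}\,dt',\qquad 0\le s\le4/b_0 .$$
If $m=1$, then $t\lesssim\varepsilon^{-2}$ on this range. For either value of $m$, the time integral of the right side of (6.3) is thus $o(\varepsilon)$.

Hence $F=\varepsilon\Phi(q_0)+o(\varepsilon)$ and $q_i=O(1)$ along the curve, so the curve stays in the strip. Differentiating (6.2) in $r$ gives, along the curve,
$$\frac d{dt}F_r=-m\lambda t^{-m/2}F^{m-1}F_r^2+\partial_r\mathcal R .$$
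For small $\varepsilon$, the function $y=F_r/(\varepsilon\Phi'(q_0))$ therefore satisfies
$$y(s)\ge\frac12+\frac{b_0}2\int_0^sy(s')^2\,ds' .$$
By comparison, $y(s)\ge(2-b_0s/2)^{-1}$, which is unbounded as $s\uparrow4/b_0$. This contradicts smoothness. Hence (H) fails at some time in the lifespan. ∎
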